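\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newenvironment{nota}{\medskip\noindent{\sc Notation}.}{\medskip}
\newenvironment{remks}{\medskip\noindent{\sc Remarks}.}{\medskip}
\newenvironment{ques}{\medskip\noindent{\sc Question}.}{\medskip}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cR{\mathcal R}\def\cN{\mathcal N}\def\cD{\mathcal D}\def\cE{\mathcal E}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Weak K.A.M. solutions and Suris potentials]{On the $C^1$ regularity of weak K.A.M. solutions and the rigidity of Suris potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a rigidity theorem of Birkhoff type for the Frenkel--Kontorova model. The potential $V$ is real-analytic, of arbitrary size, and the analytic continuation of $e^{2\pi iV'}$ is assumed to be single-valued. This class contains
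\begin{enumerate}
\item the trigonometric polynomials and all entire potentials;
\item the potentials whose derivative is meromorphic in the plane;
\item the potentials whose strip of analyticity has a natural boundary.
\end{enumerate}
If $C^1$ weak K.A.M. solutions exist for an interval of cohomology classes, however short and wherever located, then $V$ is one of the integrable potentials of Suris. For every other potential of the class, the corners of Mather's $\beta$-function are dense.
\end{abstract}

\section{Introduction}

Weak K.A.M. solutions exist for every cohomology class, but they describe invariant graphs only when they are $C^1$. The same regularity is assumed by Arnaud and Su \cite{AS} when they prove that the second derivatives of approximate solutions converge as the class varies. K.A.M. theory provides $C^1$ solutions for a Cantor set of classes. We ask here which systems have them for a whole \emph{interval} of classes.

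We consider the Frenkel--Kontorova model. Let $V:\R\to\R$ be real-analytic and $1$-periodic. The standard-like map
$$f(\theta,r)=(\theta+r+V'(\theta),\ r+V'(\theta))$$
has generating function $S(\theta,\theta')=\frac12(\theta'-\theta)^2+V(\theta)$, and its orbits solve
\begin{equation}\label{EFK}
\theta_{k+1}+\theta_{k-1}=2\theta_k+V'(\theta_k).
\end{equation}
We write $\alpha$ and $\beta$ for Mather's functions. A \emph{weak K.A.M. solution} of class $c\in\R$ is a continuous function $u$ on $\T=\R/\Z$ such that
$$u(\theta')=\min_{\theta\in\R}\big(u(\theta)+S(\theta,\theta')-c(\theta'-\theta)\big)+\alpha(c).$$

\begin{definition}
$V$ is a \emph{Suris potential} if there are $a_1,a_2$ in the open unit disc such that
$$V'(\theta)=\frac1\pi\arg(1-a_1e^{-2\pi i\theta})+\frac1\pi\arg(1-a_2e^{-2\pi i\theta}).$$
\end{definition}

Suris \cite{Su} found these potentials while classifying the standard-like maps that have a first integral of a prescribed form. They play the role that ellipses play among billiard tables, and the analogue of Birkhoff's conjecture says that they are the only integrable ones.

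The known results are either global in phase space or perturbative. If no orbit has conjugate points, then $V$ is constant, by Bialy and MacKay \cite{BM}. Fierobe and Tsodikovich \cite{FT} proved a local rigidity theorem near Suris potentials, and \cite{AMS} shows that periodic invariant graphs are fragile in families. For billiards, the conjecture was recently proved for a foliation that reaches the boundary of the phase cylinder \cite{OA}. We will make no assumption on the size of $V$ or on the position of the integrable region.

\begin{nota}
The formula $B(e^{2\pi i\theta})=e^{2\pi i(2\theta+V'(\theta))}$ defines a holomorphic function $B$ near the unit circle. In the variables $z_k=e^{2\pi i\theta_k}$, Equation \eqref{EFK} becomes
\begin{equation}\label{EB}
z_{k-1}\,z_{k+1}=B(z_k).
\end{equation}
\end{nota}

\begin{definition}
$V$ is \emph{unbranched} if any two meromorphic continuations of $B$, along paths of the Riemann sphere $\hat\C$ with the same endpoint, give the same germ. We then denote by $\cR$ the set of endpoints of the paths along which $B$ continues, and we set $Z=\hat\C\setminus\cR$.
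\end{definition}

The compact set $Z$ is not restricted. It may be empty, countable, a Cantor set, or have interior points.

\begin{theorem}\label{TMain}
For an unbranched potential $V$, the following are equivalent.
\begin{enumerate}
\item There is a $C^1$ weak K.A.M. solution of class $c$ for every $c$ in some non-empty open interval.
\item $\beta$ is differentiable on some non-empty open interval.
\item $V$ is a Suris potential.
\end{enumerate}
\end{theorem}

\begin{cor}\label{CMain}
Let $V$ be unbranched and not a Suris potential. Then the corners of $\beta$ are dense in $\R$, and for an open dense set of classes no weak K.A.M. solution is $C^1$. This holds in particular, at every non-zero coupling, if $V'\not\equiv0$ is meromorphic on $\C$ or if the strip of analyticity of $V$ has a natural boundary.
\end{cor}

The proof starts from the following statement, which is valid for every analytic potential.

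\begin{theorem}\label{THull}
Assume that $\beta$ is differentiable on an open interval containing the rational number $\omega_*$. Then there is a function $h$, holomorphic near $\R\times\{\omega_*\}$ and real at real points, such that $h(x+1,\omega)=h(x,\omega)+1$, $\partial_xh>0$ at real points, and the functions $\theta_k=h(x+k\omega,\omega)$ solve \eqref{EFK}. Moreover
\begin{equation}\label{EW}
d\theta_k\wedge d\theta_{k+1}=W(\omega)\,dx\wedge d\omega\quad\text{with }W\neq0,
\end{equation}
and $d\theta_j\wedge d\theta_k\not\equiv0$ for $j\ne k$.
\end{theorem}

We then continue the hull function $h$ in $x$. When $\omega$ is not real, the recurrence pushes the domain of $h$ upwards, and pseudoconvexity should transfer this gain to real $\omega$. A natural boundary of $B$ can block the recurrence, and the main step is to get past it (Section \ref{SReg}). After that, every singularity is confined to a finite piece of orbit, which a growth estimate forbids.

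\begin{remks}
\begin{itemize}
\item We do not prove the whole conjecture. Non-analytic potentials, and analytic ones for which $B$ has branch points, are not covered.
\item Several ingredients have predecessors. The scheme behind Theorem \ref{THull} is of R\"ussmann's type \cite{Rus}, and \cite{OA} contains a similar analyticity statement for billiards. Complex rotation numbers are used in \cite{CMS}. Growth arguments against invariant curves of entire maps go back to Ushiki \cite{Us}. Singularity confinement comes from \cite{GRP}, and degree bounds through Nevanlinna theory appear in \cite{AHH}.
\end{itemize}
\end{remks}

\begin{ques}
Is every analytic potential of minimal period $1$ that satisfies condition (2) of Theorem \ref{TMain} unbranched?
\end{ques}

\subsection{Notations}
We always write $\eta=\im\omega$. If $g$ is meromorphic on an open subset of $\C^2$, the level set $\{g=\zeta\}$ is understood to contain the indeterminacy points of $g$. The union of these sets for $\zeta\in Z$ is $g^{-1}(Z)$, and $g$ \emph{avoids} $Z$ if this union is empty. We denote by $\sigma$ the spherical area of total mass $1$, and we set
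$$\deg B=\int_\cR B^*\sigma\in(0,+\infty].$$
An isolated point of $Z$ is an essential singularity of $B$, so it forces $\deg B=\infty$. We use classical potential theory as found in \cite{AG}.

\section{Basic facts}

\subsection{Invariant graphs}
We use the following facts \cite{Ba,Ma,Za}.
\begin{itemize}
\item $\alpha$ is $C^1$, and $\beta$ is differentiable at irrational numbers.
\item $\beta$ is differentiable at $p/q$ if and only if the minimizing periodic orbits of type $(p,q)$ fill an invariant graph $\Gamma_{p/q}$. The mean of this graph is $\beta'(p/q)$.
\item The $C^1$ weak K.A.M. solutions of class $c$ correspond to the invariant graphs of mean $c$. These graphs are uniformly Lipschitz and have rotation number $\alpha'(c)$. Their orbits are minimizing and have no conjugate points.
\end{itemize}

\begin{lemma}\label{LAM}
{\rm(i)} If $\beta$ is differentiable on an open interval $I$, every periodic point lying between two graphs $\Gamma_t$, $t\in I\cap\mathbb Q$, lies on one of these graphs.

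{\rm(ii)} If $\beta$ has a corner at $p/q$, only finitely many invariant graphs have rotation number $p/q$.
\end{lemma}

\begin{proof}
(i) A point of rotation number $t_0$ lies between $\Gamma_t$ and $\Gamma_{t'}$ whenever $t<t_0<t'$. The area between these uniformly Lipschitz graphs is $\beta'(t')-\beta'(t)$, so they converge to $\Gamma_{t_0}$ as $t,t'\to t_0$.

(ii) Consider the minimal action from $\theta$ to $\theta+p$ in $q$ steps. It is analytic near each of its minimum points, because the minimizer there is unique and has no conjugate points. So the minimum points are finitely many modulo $1$, or they fill the circle, and the second case is excluded. An invariant graph contains the corresponding periodic points. Over each gap it consists of the heteroclinic minimizers in one of the two directions, and this choice determines it.
\end{proof}

\subsection{Hartogs radius}
Let $g$ be meromorphic near $(x_1,\omega_1)$. Let $R(\omega)$ be the supremum of the $R$ such that $g$ continues meromorphically to a neighborhood of $\{|x-x_1|<R\}\times\{\omega\}$. We use three known results.
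\begin{itemize}
\item[(H1)] $\log R$ is superharmonic or identically $+\infty$ (Hartogs, Levi; see \cite{Siu}). The same holds for the outer radius of an annulus, and for holomorphic continuation of holomorphic functions.
\item[(H2)] In the holomorphic case, $R(\omega)$ is the radius of convergence of $g(\cdot,\omega)$ for all $\omega$ outside a polar set.
\item[(H3)] (Chirka--Sadullaev \cite{CS}.) Let $g$ be holomorphic on a bidisc $U\times U'$. Suppose that for $\omega$ in a non-polar subset of $U$, the function $g(\omega,\cdot)$ has a single-valued holomorphic continuation to $\C$ minus a closed polar set. Then $g$ continues holomorphically to $U\times\C$ minus a closed pluripolar set.
\end{itemize}

\subsection{Growth near a puncture}
Let $g$ be meromorphic on $\{0<|t|\le1\}$. Let $N(r,a)$ be the integrated counting function of its $a$-points in $\{1/r<|t|<1\}$, and let $T(r,g)=\int N(r,a)\,d\sigma(a)$. By \cite{Ha},
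\begin{itemize}
\item $N(r,a)\le T(r,g)+O(\log r)$, uniformly in $a$;
\item $T(r,g_1g_2)\le T(r,g_1)+T(r,g_2)+O(\log r)$;
\item $T(r,g)/\log r\to\infty$ if $0$ is an essential singularity, and this ratio is bounded otherwise.
\end{itemize}

\begin{lemma}\label{LN}
If $g$ takes its values in $\cR$ and has an essential singularity at $0$, then $\liminf_{r\to\infty}T(r,B\circ g)/T(r,g)\ge\deg B$.
\end{lemma}

\begin{proof}
The function $N(r,\cdot)/T(r,g)$ has mean $1$ and is at most $1+o(1)$, so it tends to $1$ in $L^1(\sigma)$. We have $T(r,B\circ g)=\int_\cR N(r,a)\,(B^*\sigma)(da)$, and $B^*\sigma$ has bounded density on each compact subset of $\cR$.
\end{proof}

\section{Hull functions}

\subsection{Proof of Theorem \ref{THull}}
Write $\omega_*=p/q$ and $g=f^q-(p,0)$. Along $\Gamma_{p/q}$ we have $\partial\theta_q/\partial r>0$. So this graph is a regular zero set of $\theta_q-\theta-p$, and it is analytic. Translate it to $\{y=0\}$. Near this circle of fixed points, $g$ is given by
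$$x'=x+\partial_2\Phi(x,y'),\qquad y=y'+\partial_1\Phi(x,y'),$$
where $\Phi=\frac12\tau(x)y^2+O(y^3)$ and $\tau>0$. The cotangent lift of a circle diffeomorphism and a rescaling of $y$ make $\tau=1$.

Write $\Phi=H(y)+P(x,y)$. Conjugating by the map generated by a periodic function $K$ replaces $P$, up to quadratic terms, by
$$P(x,y)+K(x,y)-K(x+H'(y),y).$$
The usual averaging with $K=y^{n-1}K_n(x)$, for $n=3,4,\dots$, gives $P=O(y^n)$ with $n$ as large as we wish, and $H=\frac12y^2+O(y^3)$.

We now describe one step of a quadratic scheme. Let
$$\cD(H,\rho)=\{|y|<\rho,\ |\im x|<\rho,\ |\im(x+H'(y))|<\rho\}.$$
Assume that $|H''-1|\le\frac1{10}$ and $|P|\le\varepsilon$ on this domain. Let $0<d<\rho/10$ and $N=\lceil d^{-1}\log(1/\varepsilon)\rceil$. The letter $\Lambda$ denotes quantities bounded by $C(N/d)^C$ with $C$ absolute, and $\varepsilon\Lambda$ is assumed small. Set $M_k(y)=\max(1,|e^{2\pi ikH'(y)}|)$. The Fourier coefficients of $P$ satisfy
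$$|P_k(y)|\le\varepsilon e^{-2\pi|k|\rho}M_k(y),$$
and $|e^{2\pi ikx}|M_k(y)\le e^{2\pi|k|\rho'}$ on $\cD(H,\rho')$.

\smallskip
\emph{Resonant coefficients.} Let $0<k\le N$, and let $y_l\in(-\rho+d,\rho-d)$ satisfy $kH'(y_l)=l\in\Z$. For $|\im x|<\rho-d$, the implicit function theorem gives a holomorphic function $Y(x)=y_l+O(\varepsilon\Lambda)$ such that $g^k(x,Y(x))=(x+l,\tilde Y(x))$. Moreover
$$\tilde Y(x)-Y(x)=-\sum_{j=0}^{k-1}\partial_xP(x+jl/k,\,y_l)+O(\varepsilon^2\Lambda).$$
By exactness, the real graphs of $Y$ and $\tilde Y$ meet. Their common point is periodic, so by Lemma \ref{LAM} it lies on a circle of periodic points. By local uniqueness of $Y$, an arc of that circle lies in the graph of $Y$. Hence $\tilde Y\equiv Y$, and
$$|P_{\pm k}(y_l)|\le\varepsilon^2\Lambda e^{-2\pi k(\rho-d)}.$$

\emph{Division.} For $0<|k|\le N$, summing over these resonant points, put
$$Q_k=\sum_lP_k(y_l)\,\frac{e^{2\pi ikH'}-1}{2\pi i(kH'-l)},\qquad K_k=\frac{P_k-Q_k}{e^{2\pi ikH'}-1}.$$
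Then $|Q_k|\le\varepsilon^2\Lambda e^{-2\pi|k|(\rho-d)}M_k$, and $K_k$ is holomorphic for $|y|<\rho-d$. Outside discs of radius $d/(10N)$ around its zeros, the denominator of $K_k$ has modulus at least $M_k/\Lambda$. With the maximum principle inside these discs, we get
$$|K_k|\le\varepsilon\Lambda e^{-2\pi|k|(\rho-d)}\qquad\text{for }|y|<\rho-2d.$$
So $K=\sum K_ke^{2\pi ikx}$ is $O(\varepsilon\Lambda)$ for $|\im x|,|y|<\rho-2d$, and on $\cD(H,\rho-2d)$
$$P-P_0+K(x,y)-K(x+H'(y),y)=O(\varepsilon^2\Lambda).$$
By Cauchy's estimates, the conjugated map has generating function $H^++P^+$, where $H^+=H+P_0$ and $|P^+|\le Cd^{-C}\varepsilon^{3/2}$ on $\cD(H^+,\rho-5d)$.

\smallskip
With $d_j=2^{-j}\rho_0/20$, the scheme converges as soon as $\rho_0$ is small and $\varepsilon_0\le\rho_0^{n_0}$, where $n_0$ is absolute. The preliminary averaging ensures this. We obtain analytic coordinates near $\Gamma_{p/q}$, symplectic up to a constant factor, in which $g(x,y)=(x+H'(y),y)$.

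Since $f$ commutes with $g$, it preserves the circles $\{y=\text{const}\}$ and rotates them by $\omega=(p+H'(y))/q$. Let $h$ be the coordinate $\theta$, viewed as a function of $(x,\omega)$. Equation \eqref{EW} expresses the area form $d\theta_k\wedge d\theta_{k+1}$ in these coordinates. The last assertion is the absence of conjugate points. \qed

\subsection{Propagation along the recurrence}
From now on $V$ is unbranched and $h$ is given by Theorem \ref{THull}. The function $z=e^{2\pi ih}$ is holomorphic on $\{x\in\C/\Z:|\im x|<\delta_0\}\times U$, where $U$ is a disc centered at $\omega_*$ of radius less than $\delta_0/2$. We set $z_k(x,\omega)=z(x+k\omega,\omega)$, so that \eqref{EB} holds.

\begin{lemma}\label{LProp}
Let $z_{k-1}$ and $z_k$ be continued meromorphically to a connected open set $\cN$, and let \eqref{EB} hold near some point of $\cN$. Then $z_{k+1}$ continues meromorphically to $\cN$ if and only if $z_k$ avoids $Z$ on $\cN$. The roles of $z_{k-1}$ and $z_{k+1}$ may be exchanged.
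\end{lemma}

\begin{proof}
The condition is clearly sufficient. Conversely, assume that $G=z_{k-1}z_{k+1}$ is meromorphic on $\cN$. Let $\Omega$ be the component of $\cN\setminus z_k^{-1}(Z)$ on which $G=B\circ z_k$, and suppose that $\Omega\ne\cN$.

As $z_k^{-1}(Z)$ is a union of curves, the boundary of $\Omega$ in $\cN$ is not discrete. So some segment, free of indeterminacy points of $z_k$ and $G$, starts in $\Omega$ and leaves it for the first time at a point where $z_k=\zeta\in Z$. On the complex line of this segment, $z_k$ is locally a branched covering of a disc around $\zeta$. Lifting paths, we see that $B$ continues along all paths of the punctured disc, and that it has a limit in $\hat\C$ at $\zeta$. Since $B$ is single-valued, $\zeta\in\cR$, a contradiction.
\end{proof}

In particular, \eqref{EB} persists under simultaneous continuation of the $z_k$.

\subsection{Singularities cannot be confined}

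\begin{prop}\label{PChain}
Let $z_{-1},z_0,\dots,z_{m+2}$ be germs at a point of a ball $\cN$, obtained by simultaneous continuation of consecutive functions $z_k$. If $z_{-1},z_0,z_{m+1},z_{m+2}$ continue meromorphically to $\cN$, then so do all the others.
\end{prop}

\begin{proof}
We use induction on $m$, the case $m=0$ being empty. Let $\Omega$ be the component of $\cN\setminus z_0^{-1}(Z)$ that contains the base point. Then $z_1$ is meromorphic on $\Omega$. The induction hypothesis, applied in balls contained in $\Omega$, continues $z_2,\dots,z_m$ along every path of $\Omega$. By Lemma \ref{LProp} and \eqref{EB}, they are single-valued on $\Omega$, and $z_0,\dots,z_{m+1}$ avoid $Z$ there.

The same argument applies from the other end. Therefore $\Omega$ is also a component of $\cN\setminus z_{m+1}^{-1}(Z)$. Suppose that $\Omega\neq\cN$.

Since $dz_0\wedge dz_{m+1}\not\equiv0$, the pair $(z_0,z_{m+1})$ is a local chart outside a proper analytic set $A$. In a bidisc of such a chart, $\Omega$ is a union of horizontal discs and also a union of vertical discs. So it contains the bidisc or misses it. Hence $\Omega\supset\cN\setminus A$, and $z_0^{-1}(Z)\subset A$.

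Take a generic small disc, centered on a curve of $z_0^{-1}(Z)$, that meets $A$ only at its center. On this disc $z_0$ takes a value in $Z$ only at the center. This value is thus isolated in $Z$, so $\deg B=\infty$, and $z_1=B(z_0)/z_{-1}$ has an essential singularity at the center.

Choose $k\in\{1,\dots,m\}$ and $r_n\to\infty$ such that $T(r_n,z_k)$ is the largest of the characteristics of $z_1,\dots,z_m$ on the punctured disc. Then $z_k$ has an essential singularity, and \eqref{EB} gives
$$T(r_n,B\circ z_k)\le(2+o(1))\,T(r_n,z_k).$$
This contradicts Lemma \ref{LN}.
\end{proof}

\section{Examples and counter-examples}\label{SEx}

\subsection{Suris potentials}
For a Suris potential, $B$ is the Blaschke product
$$B(z)=\prod_{j=1,2}\frac{z-a_j}{1-\bar a_jz}=\frac{z^2+\bar az+\bar b}{bz^2+az+1},$$
so $V$ is unbranched. We recall why $f$ is integrable \cite{Su}. For $z,z'$ on the unit circle, let
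$$J(z,z')=\re\big(bzz'+a(z+z')+z/z'\big).$$
This function is symmetric, and $J=\text{const}$ is a quadratic equation in $z'$ whose roots have product $B(z)$. So $J$ is a first integral.

Let $d_j=|1-\bar a_jz|$. Up to an additive constant, $J(z,\cdot)$ is a sinusoid with extreme values $\frac12(d_1\pm d_2)^2$. Since $|d_1-d_2|\le|a_1-a_2|<d_1+d_2$, the levels of $J$ in some interval consist of analytic invariant graphs. Their means fill an interval. This proves that (3) implies (1) in Theorem \ref{TMain}.

\subsection{Other unbranched potentials}
If $V'$ is meromorphic on $\C$, then $B$ is single-valued, and the poles of $V'$ give points of $Z$. If the boundary of the strip of analyticity of $V$ is a natural boundary, then $\cR$ is an annulus. This happens for the lacunary series $\sum_ne^{-2^n}\cos(2^{n+1}\pi\theta)$. Non-constant potentials of these two kinds are not Suris potentials, whose derivatives have isolated logarithmic singularities.

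\subsection{Branched integrable potentials}
If $V$ is a Suris potential with $0\ne a_1\ne a_2$ and $n\ge2$, then $n^{-2}V(n\theta)$ is integrable and branched. So the hypothesis of Theorem \ref{TMain} cannot simply be deleted. The theorem applies to these examples once their minimal period is rescaled to $1$.

\section{Proof of the existence of regular points}\label{SReg}

Let $\delta(\omega)$ be the supremum of the $y$ such that $z$ continues meromorphically to a neighborhood of $\{0\le\im x\le y\}\times\{\omega\}$. By (H1), $\delta$ is superharmonic on $U$ or identically $+\infty$. The \emph{edge} is the set of $(x,\omega)$ with $\omega$ real and $\im x=\delta(\omega)<\infty$. Continuations to the edge are always made from below.

\begin{prop}\label{PReg}
If $\delta\not\equiv+\infty$, there is a point of the edge, with $\omega$ irrational, near which two consecutive functions $z_{k-1},z_k$ continue meromorphically.
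\end{prop}

\subsection{The case where $Z$ is polar}
Fix $\omega\in U$ with $\eta>0$. The formula
$$z(x)=B(z(x-\omega))/z(x-2\omega)$$
raises the top of the strip of definition by $\eta$, outside a closed polar set. The reversed formula lowers its bottom. So $z(\cdot,\omega)$, as a function of $e^{2\pi ix}$, continues holomorphically to $\C$ minus a closed polar set, in which we include the poles.

By (H3), $z$ continues outside a closed pluripolar set. For almost every real $\omega$, the fiber of this set is polar and $\delta(\omega)<\infty$. A closed polar set is nowhere dense in a circle, and Proposition \ref{PReg} follows.

In the rest of this section, $Z$ is not polar.

\subsection{Slopes at the edge}
After shrinking $U$, write $\delta=\delta^0-\int\log|\omega-t|\,d\mu(t)$, where $\delta^0$ is harmonic near $\bar U$ and $\mu$ is a finite positive measure. Let $t^*=\re t-i|\im t|$. For $\eta>0$ there is a holomorphic function $\varphi$ such that
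$$\delta(\omega)\ge\delta^0(\omega)-\int\log|\omega-t^*|\,d\mu(t)=\im\varphi(\omega).$$
The first two expressions agree on the real axis.

Up to a function holomorphic on $U$, $i\varphi'$ equals $\int(\omega-t^*)^{-1}d\mu$, whose imaginary part has a constant sign. So at almost every real $\omega_0$, the function $\varphi'$ has a non-tangential limit and $\mu$ has no atom. At such a point:
\begin{itemize}
\item $\varphi$ has a non-tangential limit $\varphi(\omega_0)$, and $\im\varphi(\omega_0)=\delta(\omega_0)$;
\item $\re\varphi(\omega)\to\re\varphi(\omega_0)$ as $\omega\to\omega_0$ in the upper half-plane, by dominated convergence;
\item there is a constant $C$ such that
\begin{equation}\label{ECone}
\delta(\omega)\ge\delta(\omega_0)-C|\omega-\omega_0|,
\end{equation}
and the same lower bound holds for $\im\varphi(\omega)$ when $\eta>0$.
\end{itemize}
For the last point, note that $\im\varphi-\delta^0$ decreases with $\eta$, so we may replace $\omega$ by the non-tangential point $\re\omega+i|\omega-\omega_0|$. The lower half-plane is treated in the same way.

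We fix a compact set $E$ of such points, all irrational and with a common constant $C$, whose non-empty relatively open subsets all have positive measure. By \eqref{ECone}, $\delta$ is Lipschitz on $E$.

\begin{nota}
For $\eta>0$ we use the coordinate $s=x-\varphi(\omega)$. We set $\cE=\T\times E$, and we identify $(s_0,\omega_0)\in\cE$ with the edge point $(s_0+\varphi(\omega_0),\omega_0)$.
\end{nota}

\begin{definition}
The function $z_k$ has \emph{slope} $b$ at $e\in\cE$ if it continues meromorphically to the intersection of $\{\eta>0,\ \im s<b\eta\}$ with a neighborhood of $e$ in the $(s,\omega)$-space.
\end{definition}

This condition is open in $e$, and $z_k$ has slope $-k$ everywhere.

\begin{lemma}\label{LGain}
If $k>\pi C+2$ and $z_k$ has slope $-2$ at $e$, then $z_k$ continues meromorphically near the edge point $e$.
\end{lemma}

\begin{proof}
Write $e=(x_0,\omega_0)$ in the original coordinates. Let $R$ be the Hartogs radius of $z_k$ around $x_0-i\varrho$, with $\varrho$ small. For $\omega$ near $\omega_0$,
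$$R(\omega)\ge\varrho-C|\omega-\omega_0|+\begin{cases}-2\eta&\text{if }\eta>0,\\ k|\eta|&\text{if }\eta\le0.\end{cases}$$
So the mean of $\log R$ over the circle $|\omega-\omega_0|=\varepsilon$ is at least
$$\log\varrho+\frac\varepsilon\varrho\Big(\frac{k-2}\pi-C\Big)+O(\varepsilon^2)>\log\varrho.$$
By (H1), $R(\omega_0)>\varrho$.
\end{proof}

\begin{prop}\label{PBar}
Let $k\ge0$ and $\kappa>0$. Assume that $z_{k-1}$ and $z_k$ have slope $b$ on a non-empty open set $O\subset\cE$, and that $z_{k+1}$ has slope $b-\kappa$ at no point of $O$. Then $z_{k-1}$ and $z_k$ continue meromorphically near some edge point of $\cE$.
\end{prop}

This implies Proposition \ref{PReg}. Start from $z_{-1},z_0$, which have slope $0$, and at step $k$ take $\kappa=2^{-k}$. If Proposition \ref{PBar} applies at some step, we are done. Otherwise, for every $k$, the functions $z_{k-1},z_k$ have slope $-2$ at a common point, and Lemma \ref{LGain} applies when $k$ is large.

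\subsection{Level curves near a face}
We now assume the hypotheses of Proposition \ref{PBar} and write $g=z_k$. Set
$$\tau_1=\kappa/2,\qquad\tau_{j+1}=\tau_j/100.$$
Let $b'\le b-\kappa$ be the supremum of the slopes of $z_{k+1}$ at the points of $O$. Choose a point of $O$ where it has slope $b'-\tau_5/2$, and add $(b'-\tau_5/2)\omega$ to $\varphi$. After shrinking $O$, Lemma \ref{LProp} gives the following on a neighborhood of $O$, always with $\eta>0$.
\begin{itemize}
\item[(i)] $z_{k-1}$ and $g$ are meromorphic on $\{\im s<\kappa\eta\}$.
\item[(ii)] $g$ avoids $Z$ on $\{\im s<0\}$.
\item[(iii)] Every point of $O$ is a limit of points of $g^{-1}(Z)\cap\{\im s<\tau_5\eta\}$.
\end{itemize}

\begin{nota}
For $e=(s_1,\omega_1)\in O$, $\tau\le\tau_1$ and $R$ small, let
$$G_e(\tau,R)=\{|\omega-\omega_1|\le R,\ \eta>0,\ |\re s-s_1|\le\tau R,\ 0\le\im s\le\tau\eta\}.$$
Its \emph{core} is the subset where $|\omega-\omega_1|\le R/4$, $|\re s-s_1|\le\tau R/4$ and $\im s\le\tau\eta/100$. Its \emph{arc} is $\{|\omega-\omega_1|=R,\ \eta\ge R/2\}$.

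For $\zeta\in Z$, let $\nu_e(\zeta,\tau,R)$ be the mean, over the arc, of the number of points of $\{g=\zeta\}\cap G_e(\tau,R)$ above $\omega$, counted with multiplicity.
\end{nota}

By (ii), the curve $\{g=\zeta\}$ contains no piece of a line $\{\omega=\text{const}\}$. By compactness, $\nu_e$ is then finite and upper semi-continuous in $\zeta\in Z$.

\begin{lemma}\label{LPers}
There is an absolute constant $c_0>0$ with the following property. If the core of $G_e(\tau,R)$ contains $m$ points of $\{g=\zeta\}$ above the same $\omega$, where $\zeta\in Z$, then $\nu_e(\zeta,\tau,R)\ge c_0m$.
\end{lemma}

\begin{proof}
Translate $e$ to the origin and consider the pluriharmonic function
$$\Theta=\im\Big(s+\frac{s^2\omega}{4\tau R^2}\Big)-\frac\tau{12}\,\im\Big(\omega-\frac{\omega^3}{2R^2}\Big).$$
On $G=G_e(\tau,R)$, the first term lies between
$$\tfrac14\im s+\frac{(\re s)^2\eta}{4\tau R^2}\quad\text{and}\quad\tfrac32\im s+\frac{(\re s)^2\eta}{4\tau R^2}.$$
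The function $\im(\omega-\omega^3/2R^2)$ differs from $\eta$ by at most $\frac32\eta|\omega|^2/R^2$, and it equals $\eta(2\eta^2/R^2-\frac12)$ when $|\omega|=R$. Therefore:
\begin{itemize}
\item $\Theta\ge-\tau\eta/4$ on $G$;
\item $\Theta>0$ on the faces $\im s=\tau\eta$ and $|\re s|=\tau R$;
\item $\Theta\ge0$ above the part of the half-circle $|\omega|=R$ outside the arc;
\item $\Theta\le-\tau\eta/25$ on the core.
\end{itemize}

Let $M(\omega)$ be the sum of the $m$ largest values of $\max(-\Theta,0)$ at the points of $\{g=\zeta\}\cap G$ above $\omega$, completed with zeros if there are fewer points. By (ii), these points can leave $G$ only through the faces where $\Theta>0$. So $M$ is continuous on the half-disc. Outside a discrete set it is locally a maximum of harmonic functions, hence it is subharmonic.

The boundary values of $M$ vanish outside the arc, and its mean on the arc is at most $\tau R\nu_e/4$. For $|\omega|\le R/4$, the Poisson kernel of the half-disc is $O(\eta/R^2)$ on the arc. Thus $M(\omega)\le C_1\tau\eta\,\nu_e$, with $C_1$ absolute. At the given $\omega$ we have $M(\omega)\ge m\tau\eta/25$.
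\end{proof}

Together with (iii), this gives:
\begin{itemize}
\item[(iv)] For every $e\in O$ and every small $R$, the set $g^{-1}(Z)$ meets $G_e(\tau_4,R)$ above its arc.
\end{itemize}

\begin{lemma}\label{LOmit}
Let $\zeta_1\in Z$. There are a disc $\Delta$ around $\zeta_1$ and a neighborhood $\cN$ of a point of $O$ such that $g$ takes no value in $Z\cap\Delta$ on $\cN\cap\{\eta>0,\ \im s<\tau_3\eta\}$.
\end{lemma}

\begin{proof}
Fix $e=(s_1,\omega_1)\in O$ and a small $R$. Suppose that the conclusion fails at $m$ points $e_j=(s_j',\omega_1)$ with $|s_j'-s_1|<\tau_1R/8$. Take $R'$ so small that the boxes $G_{e_j}(\tau_2,R')$ are disjoint and lie in the core of $G_e(\tau_1,R)$.

The core of each small box meets curves $\{g=\zeta\}$ with $\zeta\in Z$ arbitrarily close to $\zeta_1$. By Lemma \ref{LPers} and semi-continuity, $\nu_{e_j}(\zeta_1,\tau_2,R')\ge c_0$. The small boxes have the same arc. So above some $\omega$, the large core contains at least $c_0m$ points of $\{g=\zeta_1\}$. Lemma \ref{LPers} then gives $c_0^2m\le\nu_e(\zeta_1,\tau_1,R)$, which bounds $m$.
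\end{proof}

\subsection{Proof of Proposition \ref{PBar}}
Since $Z$ is not polar, $\cR$ has a boundary point $\zeta_1$ that is regular for the Dirichlet problem. Apply Lemma \ref{LOmit} and replace $O$ by $O\cap\cN$. Shrink $\Delta$ so that $\partial\cR\setminus\bar\Delta$ is not polar.

Let $v$ solve the Dirichlet problem on $\cR$ for continuous non-negative data, equal to $1$ at $\zeta_1$ and supported in a closed disc $\Delta'\subset\Delta$ centered at $\zeta_1$. Then $v$ is bounded, positive and non-constant, and it tends to $0$ at the regular boundary points outside $\Delta$.

The irregular boundary points outside $\Delta$ form a polar set, and $Z\cap\Delta'$ is not polar. So there is a positive superharmonic function $\psi\not\equiv\infty$ on the component of $\hat\C\setminus(Z\cap\Delta')$ containing $\cR$, which is infinite at these irregular points.

\medskip\noindent{\bf Step 1: $v\circ g$ vanishes almost everywhere on $O$.}
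By (ii), $v\circ g$ is bounded and pluriharmonic on a product of two half-discs in $\{\im s<0,\ \eta>0\}$. It is therefore the iterated Poisson integral of a bounded function $v^*$, which is its non-tangential limit almost everywhere \cite[Ch.~2]{Rud}.

Let $e=(s_0,\omega_0)\in O$ be a point where this limit exists. By Lemma \ref{LOmit} and Montel's theorem, the functions $g(s_0+Rs,\omega_0+R\omega)$ form a normal family on $\{\eta>0,\ \im s<\tau_3\eta\}$ as $R\to0$. By (iv), every limit $g_\infty$ takes a value $\zeta\in Z\setminus\Delta$.

If $g_\infty$ were not constant, it would map $\{\im s<0\}$ onto an open subset of $\cR$, by Hurwitz's theorem. On that subset we would have $v\equiv v^*(e)$, which is impossible. So $g_\infty\equiv\zeta$, and $\zeta\in\partial\cR$.

If $v^*(e)>0$, all these limits $\zeta$ are irregular, and hence
$$\psi\big(g(s_0-iR,\omega_0+iR)\big)\to\infty\quad\text{as }R\to0.$$
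But $\psi\circ g$ is positive and superharmonic in each variable. Comparison with Poisson integrals shows that the integral of the left side over a small square of points $(s_0,\omega_0)$ stays bounded. By Fatou's lemma, $v^*=0$ almost everywhere on $O$.

\medskip\noindent{\bf Step 2: the level curves of $g$ extend across the edge.}
We return to the coordinates $(x,\omega)$. By Lemma \ref{LProp}, $g$ is meromorphic and avoids $Z$ where $\im x<\delta(\omega)-(k+1)|\eta|$. Now $O$ contains a product $J\times E_1$, where $J$ is an arc and $E_1$ is open in $E$.

Let $\omega$ tend non-tangentially to real points in the iterated Poisson integral. We obtain a subset $E'\subset E_1$ of full measure such that, for $\omega\in E'$, the harmonic function $v(g(\cdot,\omega))$ vanishes on the arc $J+\varphi(\omega)$. It extends across this arc by reflection.

Let $\omega_1\in E'$ be a density point of $E'$, let $x_0$ be the center of $J+\varphi(\omega_1)$, and let $\varrho$ be small. Near $(x_0-i\varrho,\omega_1)$, write $v\circ g=-\im\xi$ with $\xi$ holomorphic.

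For $\omega\in E'$ close to $\omega_1$, the reflection continues $\xi(\cdot,\omega)$ to the disc of radius $3\varrho/2$ around $x_0-i\varrho$. By (H2), the Hartogs radius of $\xi$ is at least $3\varrho/2$ at these points, except on a polar set. A subset of $\R$ with density one at $\omega_1$ is not thin at $\omega_1$. So by (H1) the same bound holds at $\omega_1$.

Hence $\xi$ is holomorphic near $(x_0,\omega_1)$. On the edge above $\omega_1$ it is real, and $\partial_x\xi>0$ there by Hopf's lemma. We have $d\xi\wedge dg=0$, so that
\begin{equation}\label{EPhi}
g=\Phi(\xi),
\end{equation}
where $\Phi$ is a holomorphic map from a lower half-disc centered at $\xi_0=\xi(x_0,\omega_1)$ to $\cR$. This identity holds near $(x_0,\omega_1)$ in a wedge $\{\im x<\delta(\omega_1)-C'|\omega-\omega_1|\}$. It propagates upwards along vertical segments as long as $\im\xi<0$ and $g$ is meromorphic.

\medskip\noindent{\bf Step 3: $z_k$ and $z_{k-1}$ extend.}
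For small $R$, let $(x_R,\omega_R)\in g^{-1}(Z)$ be given by (iv) at the edge point $(x_0,\omega_1)$. Since $\Phi$ takes its values in $\cR$, \eqref{EPhi} forces $\im\xi(x_R,\omega_R)\ge0$.

Define $X(\omega)$ by $\xi(X(\omega),\omega)=\xi_0$. Both $x_R$ and $X(\omega_R)$ are within $O(R)$ of $x_0$, and $\partial_x\xi(x_0,\omega_1)>0$. Therefore
$$\im X(\omega_R)\le\im x_R+O(R^2).$$
At the point $(X(\omega_R),\omega_R)$ we thus have $\im s\le\tau_4\eta+O(R^2)<\kappa\eta$. By (i), $g$ and $z_{k-1}$ are meromorphic near this point.

On the line $\{\omega=\omega_R\}$, $g$ is then a meromorphic function of $\xi$ near $\xi_0$, and it equals $\Phi(\xi)$ when $\im\xi<0$. So $\Phi$ continues meromorphically to $\xi_0$, and $g=z_k$ continues near $(x_0,\omega_1)$.

Finally, move $x_0$ slightly along the edge so that $\Phi(\xi_0)\ne0,\infty$ and $\Phi'(\xi_0)\ne0$. In the coordinates $(\xi,\omega)$, Equation \eqref{EW} shows that $\partial_\omega\log z_{k-1}$ is the restriction of a function $A$ that is holomorphic near $(\xi_0,\omega_1)$. So $z_{k-1}\exp(-\int_{\omega_1}^\omega A)$ is a function of $\xi$ alone. It is meromorphic near $(X(\omega_R),\omega_R)$, so it continues to $\xi_0$ in the same way as $\Phi$. Hence $z_{k-1}$ also continues near $(x_0,\omega_1)$. \qed

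\section{Proof of the rigidity}

\subsection{Proof of Theorem \ref{TMain}}
We saw in Section \ref{SEx} that (3) implies (1).

Assume (1). By Lemma \ref{LAM}(ii), $\alpha'$ is constant on no sub-interval of the given interval of classes. So $\alpha'$ is strictly increasing there, and $\beta$ is differentiable on its image. This is (2).

Assume (2), and let $z$ and $\delta$ be as above. We first show that $\delta\equiv+\infty$. Otherwise, Proposition \ref{PReg} gives an irrational $\omega_1$ and an open arc of the circle $\{\im x=\delta(\omega_1)\}\times\{\omega_1\}$ near which $z_0$ and $z_1$ both continue meromorphically. Every orbit of the rotation by $\omega_1$ visits this arc infinitely often in the past and in the future. By Proposition \ref{PChain}, $z$ then continues near every point of the circle. This contradicts the definition of $\delta(\omega_1)$.

So $\delta\equiv+\infty$, and by the real symmetry $z$ is meromorphic on $(\C/\Z)\times U$. It avoids $Z$ by Lemma \ref{LProp}. Fix a real $\omega\in U$ and view $z$ as a non-constant meromorphic function of $t=e^{2\pi ix}\in\C^*$. By Picard's theorem, $Z$ has at most two points. The functions $z_{\pm1}$ are obtained from $z$ by rotations of $t$, and $B\circ z=z_{-1}z_1$. There are two cases.
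\begin{itemize}
\item If $z$ is rational in $t$, then $\deg B\cdot\deg z\le2\deg z$.
\item Otherwise, by symmetry, $z$ has an essential singularity at $0$. We have $T(r,B\circ z)\le2T(r,z)+O(\log r)$, and Lemma \ref{LN} applies.
\end{itemize}
In both cases $\deg B\le2$. So $Z$ has no isolated point. Being finite, it is empty, and $B$ is a rational function of degree at most $2$.

On the unit circle, $B$ has modulus $1$ and winding number $2$. It is therefore a Blaschke product with two zeros $a_1,a_2$ in the unit disc. This gives the formula defining Suris potentials, up to an additive constant. The constant vanishes because both sides have mean zero. \qed

\subsection{Proof of Corollary \ref{CMain}}
By Theorem \ref{TMain}, every interval contains a corner of $\beta$. Equivalently, $\alpha'$ is strictly increasing on no interval, so the interiors of the intervals on which it is constant form an open dense set. By Lemma \ref{LAM}(ii), each of these intervals contains only finitely many classes that have a $C^1$ weak K.A.M. solution. Removing them leaves an open dense set. The last sentence of the corollary follows from Section \ref{SEx}. \qed

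\end{document}
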